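\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\dif}{\mathrm{d}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OT}{\mathcal{O}_T}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\diver}{div}

\begin{document}

\title[Strong solutions of SPDEs with nonlinear gradient noise]{Strong Solutions of Stochastic Partial Differential Equations with Nonlinear Gradient Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
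We prove that second order quasilinear SPDEs on the torus have global solutions that are continuous in $W^{m,p}$, with moment bounds, in every dimension. The noise may contain a nonlinear gradient term, whose size is restricted only by stochastic parabolicity. In particular, viscous conservation laws with stochastic flux do not form shocks. The main step is a De Giorgi--Nash--Moser theorem for linear SPDEs whose coefficients, including those of the gradient noise, are only bounded and measurable. For semilinear equations of arbitrary order, we also weaken the condition on the initial value in Hofmanov\'a's regularity theorem, reaching the best exponent up to the endpoint.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the Cauchy problem
\begin{equation}\label{eq}
\begin{split}
\dif u&=\big[\diver\big(A(x,u)\nabla u+f(x,u)\big)+f_0(x,u)\big]\dif t
+\sum_{k\geq1}\big[B_k(x,u)\cdot\nabla u+\sigma_k(x,u)\big]\dif W_k,\\
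u(0)&=u_0,
\end{split}
\end{equation}
where $x\in\T^N$, $t\in(0,T)$, the $W_k$ are independent Wiener processes, and the pair $(A,B)$ is stochastically parabolic. Our goal is to show that the solution keeps the spatial regularity of $u_0$ for all time and to bound the moments of its Sobolev norms.

For semilinear equations of order $2l$, driven by a finite-dimensional noise that contains no derivatives of $u$, Hofmanov\'a \cite[Theorem 2.1]{H} proved that the solution is continuous in $W^{m,p}$ and
\begin{equation}\label{hof}
\E\sup_{t\leq T}\|u(t)\|_{W^{m,p}}^q\leq C\big(1+\E\|u_0\|_{W^{m,p}}^q+\E\|u_0\|_{W^{1,mp}}^{mq}\big).
\end{equation}
Debussche, De Moor and Hofmanov\'a \cite{DDH} obtained spatial regularity for quasilinear second order equations with $B=0$. They subtract a stochastic convolution and apply the deterministic De Giorgi--Nash--Moser theorem (see also \cite{HWW}). Agresti, Sauerbrey and Veraar \cite{ASV} allowed a gradient noise with $B$ independent of $u$ and of class $C^{3+\delta}$ in $x$, which they remove by a stochastic flow. Their method gives no moments. When $B$ depends on $u$, there are global solutions of low regularity (see \cite{FG}, \cite{DGe}, \cite{BV}) and local regular solutions (see \cite{AV}). Geiss and Gess \cite{GG} recently showed for viscous conservation laws with stochastic flux that a regular solution lives as long as a H\"older norm stays bounded. They point out that it is unknown whether shocks can form, even if the flux does not depend on $x$.

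The obstacle is that the gradient noise scales like the diffusion, so it cannot be treated as a perturbation. Nor is a stochastic flow available, because $B(x,u)$ is a priori only bounded. What is needed is a H\"older estimate for the linear equation with bounded measurable coefficients. For that equation Dareiotis and Gerencs\'er proved boundedness \cite{DG1}, a weak Harnack inequality and almost sure continuity at each fixed point \cite{DG2}. Three open problems are listed in \cite{ASV}: H\"older continuity for rough noise coefficients, a deterministic H\"older exponent, and moments of the H\"older norm. The last two are posed there even for smooth noise coefficients.

We solve these three problems in Theorem \ref{holder}. The usual oscillation over a space-time cylinder is not adapted. We replace it by the distance of $u(t)$ from the constants in an exponentially weighted $L^q$ space, taken at a single time. We show that, on halving the scale, the $q$-th moment of this distance is multiplied by a factor that tends to zero as $q\to\infty$. A Campanato type iteration and Kolmogorov's criterion then bound the $q$-th moment of a $C^\alpha$ norm, where the product $\alpha q$ is as large as we like. Hence the reciprocal of the length scale on which $u$ has small oscillation has moments of all orders. This is what the energy estimates in $W^{m,p}$ require.

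The outcome is Theorem \ref{main}, an estimate of the form \eqref{hof} for \eqref{eq}. It implies that weak solutions become regular instantly and that the shocks discussed in \cite{GG} do not occur. These arguments are specific to second order. For the equations of order $2l$ treated in \cite{H}, a separate and more elementary argument improves \eqref{hof} itself: the number $m$ in its last term can be replaced by any $s>m-1$, and in general by no $s<m-1$.

Section 2 contains the hypotheses and the statements. Section 3 provides energy inequalities and two estimates in Sobolev spaces. The results are proved in Section 4.

\section{Setting and main results}

Let $\T^N=\R^N/\mathbb Z^N$, $T\in(0,\infty)$ and $\OT=[0,T]\times\T^N$. Functions on $\T^N$ are identified with periodic functions on $\R^N$. Function spaces are over $\T^N$ unless a domain is shown, and $|\cdot|$ denotes Euclidean and $\ell^2$ norms. The $W_k$ are independent standard Wiener processes on a filtered probability space $(\Omega,\F,(\F_t),\PP)$ satisfying the usual conditions. Initial values are $\F_0$-measurable random variables in $L^2$.

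We call a pair $(a,b)\in\R^{N\times N}\times\ell^2(\R^N)$ \emph{parabolic} if
\begin{equation}\label{par}
|a\zeta|\leq\Lambda|\zeta|,\qquad a\zeta\cdot\zeta-\frac12\sum_{k}(b_k\cdot\zeta)^2\geq\nu|\zeta|^2,\qquad\zeta\in\R^N.
\end{equation}
The constants $\nu,\Lambda>0$ are fixed throughout. Note that \eqref{par} gives $|b\cdot\zeta|^2\leq2\Lambda|\zeta|^2$.

The coefficients $A,B,f,f_0,\sigma$ are functions of $(x,\xi)\in\T^N\times\R$ with values in $\R^{N\times N}$, $\ell^2(\R^N)$, $\R^N$, $\R$ and $\ell^2$, respectively. For $m\geq1$ we say that $(\mathrm H_m)$ holds if they are of class $C^m$ and
\begin{enumerate}
\item[(i)] $(A,B)$ is parabolic at every point and has bounded derivatives up to order $m$;
\item[(ii)] $f,f_0,\sigma$ and their derivatives up to order $m$ are bounded by $C(1+|\xi|)$, and $\partial_\xi f$, $\partial_\xi f_0$, $\partial_\xi\sigma$ are bounded.
\end{enumerate}
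This covers all the second order equations of \cite{H}, for which $A=A(x)$ and $B=0$.

A \emph{weak solution} is an adapted process with paths in $C([0,T];L^2)\cap L^2(0,T;W^{1,2})$ that satisfies the time-integrated equation when tested against smooth functions of $x$. Our main result is the following.

\begin{thm}\label{main}
Let $m\in\N$, $p\in[2,\infty)$, $\beta\in(0,1)$ and assume $(\mathrm H_m)$. If $u_0\in W^{m,p}\cap C^\beta$ almost surely, then \eqref{eq} has a unique weak solution, and its paths belong to
$$C([0,T];W^{m,p})\cap L^2(0,T;W^{m+1,2}).$$
For every $q\in(0,\infty)$ there are $Q=Q(N,\nu,\Lambda,m,p,q,\beta)<\infty$ and a constant $C$ independent of $u_0$ such that
\begin{equation}\label{mainest}
\E\sup_{t\leq T}\|u(t)\|_{W^{m,p}}^q\leq C\big(1+\E\|u_0\|_{W^{m,p}}^q+\E\|u_0\|_{C^\beta}^{Q}\big).
\end{equation}
\end{thm}

If $mp>N$, then $W^{m,p}\subset C^\beta$ for small $\beta$, so $u_0\in W^{m,p}$ is the only regularity required.

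\begin{cor}\label{smoothing}
Assume $(\mathrm H_m)$. Every weak solution of \eqref{eq} has paths in $C((0,T];W^{m,p})$ for all $p<\infty$, and hence in $C((0,T];C^{m-1,\lambda})$ for all $\lambda\in(0,1)$.
\end{cor}

The next corollary concerns the viscous conservation law
\begin{equation}\label{scl}
\dif u=\nu\Delta u\,\dif t+\sum_k\diver\big(\Phi_k(x,u)\big)\circ\dif W_k,\qquad\diver_x\Phi_k=0.
\end{equation}
As in \cite{GG}, it is understood in It\^o form, that is, as \eqref{eq} with $B=\partial_\xi\Phi$, $A=\nu I+\frac12\sum_kB_k\otimes B_k$ and $f,f_0,\sigma$ equal to zero. We impose no smallness or growth condition on $\Phi$.

\begin{cor}\label{noshock}
Let $m,p,\beta,u_0$ be as in Theorem \ref{main} and let $\Phi:\T^N\times\R\to\ell^2(\R^N)$ be of class $C^{m+1}$. Then \eqref{scl} has a unique weak solution that is continuous on $\OT$. Its paths belong to $C([0,T];W^{m,p})\cap L^2(0,T;W^{m+1,2})$.
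\end{cor}

These results rest on an estimate for the linear equation
\begin{equation}\label{lin}
\dif u=\big[\diver(a\nabla u+h)+h_0\big]\dif t+\sum_k\big[b_k\cdot\nabla u+g_k\big]\dif W_k,\qquad u(0)=u_0.
\end{equation}
Whenever we refer to \eqref{lin}, the random fields $a,b,h,h_0,g$ are jointly measurable, predictable in $(\omega,t)$ and Borel in $x$. The pair $(a,b)$ is parabolic at every point, and
$$H:=|h|+|h_0|+|g|$$
belongs to $L^2(\OT)$ almost surely.

\begin{thm}\label{holder}
Let $K>0$ and $\beta\in(0,1)$. There is $q_0=q_0(N,\nu,\Lambda,K,\beta)>\max\{K,4\}$ such that, for all $q\geq q_0$, the weak solution of \eqref{lin} satisfies
\begin{align}
\E\|u\|^q_{C^{K/q}(\OT)}&\leq C\big(\E\|u_0\|_{C^\beta}^q+\E\|H\|_{L^q(\OT)}^q\big),\label{hol1}\\
\E\|u\|^q_{C^{K/q}([t_0,T]\times\T^N)}&\leq C_{t_0}\big(\E\|u_0\|_{L^q}^q+\E\|H\|_{L^q(\OT)}^q\big),\qquad t_0\in(0,T).\label{hol2}
\end{align}
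The constants depend on $(a,b)$ only through $\nu$ and $\Lambda$. In either line, if the norms on the right are finite almost surely, then so is the norm on the left.
\end{thm}

Finally, we return to the setting of \cite{H}. Let $-\mathcal A$ be a strongly elliptic, formally symmetric, positive and invertible operator of order $2l$ with smooth coefficients. For real numbers $a_\gamma$, consider
\begin{equation}\label{high}
\dif u=\Big[\mathcal Au+\sum_{|\gamma|\leq2l-1}a_\gamma\D^\gamma f_\gamma(u)\Big]\dif t+\sum_{k=1}^d\sigma_k(x,u)\,\dif W_k,\qquad u(0)=u_0.
\end{equation}

\begin{thm}\label{sharp}
Let $m\geq2$, $p\in[2,\infty)$, $q\in(2,\infty)$ and $s\in(m-1,m)$. Suppose that $f_\gamma\in C^m(\R)\cap C^{2l-1}(\R)$ and $\sigma_k\in C^m(\T^N\times\R)$ have bounded derivatives of orders $1,\dots,m$. If $u_0\in L^q(\Omega;W^{m,p})\cap L^{sq}(\Omega;W^{1,sp})$, then the mild solution of \eqref{high} is continuous in $W^{m,p}$ and
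\begin{equation}\label{sharpest}
\E\sup_{t\leq T}\|u(t)\|_{W^{m,p}}^q\leq C\big(1+\E\|u_0\|_{W^{m,p}}^q+\E\|u_0\|_{W^{1,sp}}^{sq}\big).
\end{equation}
For $1\leq s<m-1$ this estimate is false in general.
\end{thm}

\begin{rem}
We do not determine the best values of $Q$ and $q_0$, and we do not decide the case $s=m-1$ of \eqref{sharpest}. In Theorem \ref{holder} the H\"older exponent decreases as the order of the moment grows, and the free terms must be more integrable than in \cite{ASV}.
\end{rem}

\section{Preliminaries}

We use three standard facts about \eqref{lin}.

First, it has a unique weak solution, and continuity in $L^2$ follows from the other requirements in the definition (see \cite{KR}). Uniqueness is local: if the data of two such equations agree up to a stopping time on an event in $\F_0$, then so do the solutions.

Second, suppose that $u_0,a,b,h,h_0,g$ and each of their $x$-derivatives are bounded by deterministic constants. Then $u$ has paths in $C([0,T];W^{j,2})$ for every $j$. See \cite[Theorem 4.1]{GGK} for $\R^N$; the periodic case follows by a cut-off and induction on $j$.

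Third, let $F\in C^2(\R)$ have a bounded second derivative and let $\psi$ be Lipschitz on $\T^N$. Then It\^o's formula holds in the form
\begin{equation}\label{ito}
\begin{split}
\dif\int F(u)\psi={}&\int\Big[-(a\nabla u+h)\cdot\nabla\big(F'(u)\psi\big)+F'(u)h_0\psi+\tfrac12F''(u)|b\cdot\nabla u+g|^2\psi\Big]\dif t+\dif M,\\
\dif M={}&\sum_k\Big(\int F'(u)(b_k\cdot\nabla u+g_k)\psi\Big)\dif W_k.
\end{split}
\end{equation}
This is \cite[Proposition A.1]{DHV}, after localization and approximation of $\psi$. Here and below, an integral without a domain or a measure is taken over $\T^N$. If $F$ is convex and $\psi\geq0$, then \eqref{par} and Young's inequality give, with $C=C(\nu,\Lambda)$,
\begin{equation}\label{energy}
\begin{split}
&\dif\int F(u)\psi+\frac{3\nu}4\int F''(u)|\nabla u|^2\psi\;\dif t\\
&\quad\leq C\int\Big[F''(u)\big(|h|^2+|g|^2\big)\psi+|F'(u)||h_0|\psi+|F'(u)|\big(|\nabla u|+|h|\big)|\nabla\psi|\Big]\dif t+\dif M.
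\end{split}
\end{equation}

The next two propositions are routine, and we prove them in the form needed later. The quadratic variation of $M$ is denoted by $[M]$.

\begin{prop}\label{moment}
Let $Y\geq1$ be a continuous semimartingale with local martingale part $M$, and let $X,Z\geq0$ be predictable with integrable paths. Suppose that
$$\dif Y+X\dif t\leq(c_1Y+Z)\dif t+\dif M,\qquad\dif[M]\leq Y(c_2X+c_1Y+Z)\dif t.$$
If $\kappa>0$ and $(\kappa-1)c_2\leq1$, then for $t\leq T$
$$\E\sup_{s\leq t}Y(s)^\kappa+\E\int_0^tY^{\kappa-1}X\,\dif s\leq C\Big(\E Y(0)^\kappa+\E\int_0^tZ^{\kappa\vee1}\dif s\Big),\qquad C=C(c_1,c_2,\kappa,T).$$
\end{prop}

\begin{proof}
Since $Y\geq1$, we have $Y^{\kappa-1}Z\leq Y^\kappa+Z^{\kappa\vee1}$. It\^o's formula therefore gives
$$\dif Y^\kappa+\tfrac\kappa2Y^{\kappa-1}X\dif t\leq C\big(Y^\kappa+Z^{\kappa\vee1}\big)\dif t+\kappa Y^{\kappa-1}\dif M.$$
By stopping, we may assume that all terms are integrable. Taking expectations and using Gronwall's lemma bounds $\sup_s\E Y(s)^\kappa$ and $\E\int_0^tY^{\kappa-1}X\dif s$. By the Burkholder--Davis--Gundy inequality, the expected supremum of the stochastic integral is at most
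$$\tfrac12\E\sup_{s\leq t}Y(s)^\kappa+C\,\E\int_0^tY^{\kappa-1}(X+Y+Z)\,\dif s,$$
and the claim follows.
\end{proof}

\begin{prop}\label{Lq}
Let $q\geq2$ and let $u$ solve \eqref{lin}. Suppose that $|u|^{q-2}H^2\leq c|u|^q+\Theta$ for a constant $c$ and a predictable $\Theta\geq0$, and that $u_0\in L^q$ and $\Theta\in L^1(\OT)$ almost surely. Then $u\in C([0,T];L^q)$ and $|u|^{q-2}|\nabla u|^2\in L^1(\OT)$ almost surely, \eqref{ito} and \eqref{energy} hold for $F=|\cdot|^q$, and
\begin{equation}\label{Lqest}
\E\sup_{s\leq t}\|u(s)\|_{L^q}^q\leq C\Big(1+\E\|u_0\|_{L^q}^q+\E\int_0^t\|\Theta(s)\|_{L^1}\dif s\Big),\qquad t\leq T.
\end{equation}
If $H\in L^q(\OT)$, one can take $\Theta=H^q$.
\end{prop}

\begin{proof}
Define $F_n$ by $F_n''(\xi)=q(q-1)(|\xi|\wedge n)^{q-2}$ and $F_n(0)=F_n'(0)=0$. Then $|F_n'|\leq|\xi|F_n''$ and $\xi^2F_n''\leq CF_n$, uniformly in $n$. Hence $(F_n')^2\leq CF_nF_n''$ and $F_n''(u)H^2\leq C(F_n(u)+\Theta)$. By \eqref{energy} with $\psi=1$, Proposition \ref{moment} applies with $\kappa=1$ to
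$$Y=1+\int F_n(u),\qquad X=\frac\nu2\int F_n''(u)|\nabla u|^2,\qquad Z=C\|\Theta\|_{L^1}.$$
Monotone convergence gives \eqref{Lqest}. After localization it also shows that $\sup_t\|u(t)\|_{L^q}<\infty$ and $|u|^{q-2}|\nabla u|^2\in L^1(\OT)$ almost surely.

We can now let $n\to\infty$ in \eqref{ito} by dominated convergence. For the stochastic integral, the squared $\ell^2$ norm of the integrand is dominated by $C\|u\|_{L^q}^q\int|u|^{q-2}(|\nabla u|^2+H^2)$. In particular $t\mapsto\|u(t)\|_{L^q}$ is continuous. Since $u$ is weakly continuous in the uniformly convex space $L^q$, it is strongly continuous.
\end{proof}

For $m\in\N$, $p\geq2$, $\alpha\in(0,1)$ and a smooth function $z$, put $P=mp+2$ and
\begin{equation}\label{IDR}
\mathcal I(z)=\sum_{j=1}^m\int|\D^jz|^{P/j},\quad
\mathcal D(z)=\sum_{|\gamma|=m}\int|\D^\gamma z|^{p-2}|\nabla\D^\gamma z|^2,\quad
\mathcal R(z)=\big(1+\|z\|_{C^\alpha}\big)^{1/\alpha}.
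\end{equation}
The following inequality is a higher order version of a classical way of exploiting small oscillation (cf.\ \cite[Chapter II]{LSU}).

\begin{prop}\label{interp}
For every $\varepsilon>0$ there is $C_\varepsilon$, independent of $z$, such that
$$\mathcal I(z)\leq\varepsilon\mathcal D(z)+C_\varepsilon\mathcal R(z)^P.$$
\end{prop}

\begin{proof}
Let $\eta\in(0,1)$ and $\rho=\eta^{1/\alpha}/\mathcal R(z)$. Let $z_\rho$ be a mollification of $z$ at scale $\rho$, and put $\tilde z=z-z_\rho$. Then $\|\tilde z\|_{L^\infty}\leq\eta$, and $\|\D^jz_\rho\|_{L^\infty}\leq C\rho^{-j}$ for $j\geq1$. Set $J=\rho^{-P}+\sum_{|\gamma|=m}\int|\D^\gamma z|^{P/m}$. The Gagliardo--Nirenberg inequality \cite{Ni} gives
\begin{equation}\label{gn}
\|\D^j\tilde z\|_{L^{P/j}}\leq C\|\tilde z\|_{L^\infty}^{1-j/m}\|\tilde z\|_{W^{m,P/m}}^{j/m}\leq C\eta^{1-j/m}J^{j/P},\qquad0\leq j\leq m,
\end{equation}
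where $P/0=\infty$. In particular $\mathcal I(z)\leq CJ$.

Let $w=\D^\gamma z$ with $|\gamma|=m$. Write $|w|^{P/m}=|w|^{P/m-2}w\,(\D^\gamma\tilde z+\D^\gamma z_\rho)$ and integrate by parts once in the first term. By H\"older's inequality,
\begin{align*}
\int|w|^{P/m}&\leq C\int\big(|w|^{\frac{p-2}2}|\nabla w|\big)\,|w|^{\frac{p-2}2+\frac2m}\,|\D^{m-1}\tilde z|+C\rho^{-m}\int|w|^{P/m-1}\\
&\leq C\,\mathcal D(z)^{\frac12}J^{\frac12-\frac{m-1}P}\|\D^{m-1}\tilde z\|_{L^{P/(m-1)}}+C\rho^{-m}J^{1-\frac mP}.
\end{align*}
We sum over $\gamma$ and use \eqref{gn} and Young's inequality. This gives $J\leq C\eta^{2/m}\mathcal D(z)+C\rho^{-P}$ with $C$ independent of $\eta$. It remains to choose $\eta$ small.
\end{proof}

The last estimate of this section is needed only for Theorem \ref{sharp}. It is a variant of known fractional composition estimates (see \cite{BM} and \cite[Chapter 5]{RS}). We write $H^{\theta,p}$ for the Bessel potential spaces.

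\begin{prop}\label{comp}
Let $m\geq2$, $p\geq2$ and $m-1<s'<s<m$. If $G\in C^m(\T^N\times\R)$ has bounded derivatives of orders $1,\dots,m$, then
$$\|G(\cdot,z)\|_{H^{s',p}}\leq C\big(1+\|z\|_{W^{1,sp}}^s+\|z\|_{W^{m,p}}^{s/m}\big).$$
\end{prop}

\begin{proof}
By mollification we may assume that $z$ is smooth. The Besov space $B^s_{p,\infty}$ embeds in $H^{s',p}$ and is normed by $\|v\|_{L^p}+\sup_{0<|y|\leq1}|y|^{-s}\|\Delta_y^mv\|_{L^p}$, where $\Delta_y^m$ is the $m$-th difference with step $y$ (see \cite{RS}). As $G$ grows linearly, only the differences need to be estimated.

Fix $x$ and $y$. Put $\zeta(\theta)=z(x+\theta y)$, $\chi(\theta)=G(x+\theta y,\zeta(\theta))$ and
$$\mu=|y|+\sum_{j=1}^m\Big(\int_0^m|\zeta^{(j)}|\,\dif\theta\Big)^{1/j}.$$
We have $|\Delta_y^mG(\cdot,z)(x)|\leq C\int_0^m|\chi^{(i)}|\dif\theta$ both for $i=1$ and for $i=m$. The choice $i=1$ gives the bound $C\mu$. If $\mu\leq1$, then $\sup_{[0,m]}|\zeta^{(j)}|\leq\mu^j+\mu^{j+1}\leq2\mu^j$ for $1\leq j<m$, so the chain rule and the choice $i=m$ give the bound $C\mu^m$. Thus $|\Delta_y^mG(\cdot,z)(x)|\leq C\mu^s$ in all cases. Since $sp\geq m$, Minkowski's inequality yields
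$$\|\Delta_y^mG(\cdot,z)\|_{L^p}\leq C|y|^s\Big(1+\sum_{j=1}^m\|\D^jz\|_{L^{sp/j}}^{s/j}\Big).$$
Finally, the Gagliardo--Nirenberg inequality with $\vartheta=\frac{j-1}{m-1}$ gives
\[\|\D^jz\|_{L^{sp/j}}\leq C\|z\|_{W^{1,sp}}^{1-\vartheta}\|z\|_{W^{m,sp/m}}^\vartheta\leq C\big(\|z\|_{W^{1,sp}}+\|z\|_{W^{m,p}}^{1/m}\big)^j.\qedhere\]
\end{proof}

\section{Proof of the main results}

The argument has four steps, each stated as a proposition. We first prove a decay estimate at a single scale for the linear equation and deduce Theorem \ref{holder}. We then construct smooth approximate solutions of \eqref{eq}, to which that theorem applies. Next we bound them in $W^{m,p}$. A stability estimate in $L^1$ then gives convergence and uniqueness. Theorem \ref{sharp} is independent of these steps and is proved last.

Fix $x_0\in\T^N$. For $r\in(0,1]$ define
$$\varphi_r(x)=(2r)^{-N}e^{-(|x_1|+\dots+|x_N|)/r},\qquad\av{z}_r=\int_{\R^N}z(x)\varphi_r(x-x_0)\,\dif x,\qquad\|z\|_{q,r}=\big(\E\av{|z|^q}_r\big)^{1/q}.$$
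Each $\varphi_r$ is a probability density with $|\nabla\varphi_r|\leq\sqrt N\varphi_r/r$ and $\varphi_{r/2}\leq2^N\varphi_r$. Its periodization is bounded by $Cr^{-N}$. We also have the Poincar\'e inequality (see \cite{BL})
\begin{equation}\label{poincare}
\av{|z-\av z_1|^2}_1\leq4\av{|\nabla z|^2}_1.
\end{equation}

We apply \eqref{energy} with $\psi$ equal to the periodization of $\varphi_r(\cdot-x_0)$. Suppose first that $H=0$ and that $(F')^2\leq F''\Gamma$ for some function $\Gamma\geq0$. Put $X_F=\av{F''(u)|\nabla u|^2}_r$. The inequalities of Young and Cauchy--Schwarz give
\begin{equation}\label{weighted}
\dif\av{F(u)}_r+\frac\nu2X_F\,\dif t\leq\frac C{r^2}\av{\Gamma(u)}_r\,\dif t+\dif M,\qquad\dif[M]\leq C\av{\Gamma(u)}_rX_F\,\dif t,
\end{equation}
with $C=C(N,\nu,\Lambda)$. For $F=|\cdot|^q$ and any $q\geq2$ we may take $\Gamma=2F$.

For general $H$ and $F=|\cdot|^q$, the drift on the right is replaced by $C_qr^{-2}\av{|u|^q+r^qH^q}_r$. Moreover, if $c$ is an $\F_s$-measurable random number, then $u-c$ solves the same equation from time $s$ on. Gronwall's lemma therefore gives
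\begin{equation}\label{short}
\|u(t)-c\|_{q,r}^q\leq C_q\Big(\|u(s)-c\|_{q,r}^q+r^{q-N-2}\,\E\|H\|^q_{L^q(\OT)}\Big),\qquad s\leq t\leq s+r^2.
\end{equation}
By \eqref{weighted}, the constant in \eqref{short} is \emph{independent of $q$} when $H=0$.

The logarithmic test function in the next proof goes back to Moser \cite{Mo}, and it was used for SPDEs in \cite{DG2}. Here it is combined with the power $|u|^q$, so that no bound on $\sup|u|$ is needed.

\begin{prop}[Decay at one scale]\label{decay}
For every $\delta>0$ there is $q_1=q_1(N,\nu,\Lambda,\delta)$ with the following property. Let $q\geq q_1$ and $r\in(0,1]$. Let $u$ solve \eqref{lin} with $H=0$ on $[s,s+\frac34r^2]$, and suppose that $\|u(s)\|_{q,r}<\infty$. Then there is $c\in L^q(\Omega,\F_s)$ such that
$$\big\|u\big(s+\tfrac34r^2\big)-c\big\|_{q,r/2}^q\leq\delta\,\|u(s)\|_{q,r}^q.$$
\end{prop}

\begin{proof}
In this proof, constants depend only on $N,\nu,\Lambda$. Parabolic rescaling preserves \eqref{par}, and the period plays no role in \eqref{weighted}. So we may take $s=0$, $x_0=0$ and $r=1$. Put $\tau=\frac34$.

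Let $\lambda=\av{|u(0)|^q}_1^{1/q}$, and choose an $\F_0$-measurable sign $\varsigma$ such that $\av{\one_{\{\varsigma u(0)>0\}}}_1\leq\frac12$. On $\{\lambda=0\}$ the solution vanishes, so we may assume $\E\lambda^q>0$. Replace $u$ by $\varsigma u/\lambda$ and $\PP$ by $\lambda^q\PP/\E\lambda^q$. The density is $\F_0$-measurable, so the $W_k$ remain independent Wiener processes and the equation still holds. We may thus assume that
\begin{equation}\label{normal}
\av{|u(0)|^q}_1=1,\qquad\av{\one_{\{u(0)>0\}}}_1\leq\tfrac12\qquad\text{almost surely}.
\end{equation}
We will find a number $L\geq1$ such that $\E\av{|u(\tau)+L/q|^q}_{1/2}\leq\delta$ for all large $q$. For the original solution this is the assertion with $c=-\varsigma\lambda L/q$. Let $\mu_r$ denote the measure $\PP\otimes\dif t\otimes\varphi_r\dif x$ on $\Omega\times(0,\tau)\times\R^N$.

\emph{Step 1: uniform integrability of $|u|^q$.} Let $F=|\cdot|^q$ and $Y=1+\av{|u|^q}_1$. By \eqref{weighted} and Proposition \ref{moment}, there is $\kappa=\kappa(N,\nu,\Lambda)\in(1,1+\frac1N]$ such that
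\begin{equation}\label{supY}
\E\sup_{t\leq\tau}Y^\kappa+\E\int_0^\tau Y^{\kappa-1}X_F\,\dif t\leq C.
\end{equation}
The function $V=|u|^{q/2}\varphi_1^{1/2}$ satisfies $\|V\|_{L^2(\R^N)}^2\leq Y$. Since $q^2/4\leq q(q-1)$, it also satisfies $\|V\|^2_{W^{1,2}(\R^N)}\leq C(X_F+Y)$. For $1\leq\kappa\leq1+\frac1N$ the Gagliardo--Nirenberg inequality implies
\begin{equation}\label{sob}
\|V\|_{L^{2\kappa}(\R^N)}^{2\kappa}\leq C\|V\|_{W^{1,2}(\R^N)}^2\|V\|_{L^2(\R^N)}^{2\kappa-2}.
\end{equation}
As $\kappa\leq2$, we have $\varphi_{1/2}\leq C\varphi_1^\kappa$. Hence \eqref{supY} and \eqref{sob} give
\begin{equation}\label{ui}
\int|u|^{q\kappa}\,\dif\mu_{1/2}\leq C.
\end{equation}

\emph{Step 2: a logarithmic estimate.} Put $\xi_q=1-q^{-3/4}$ and $S=\{u\notin[-2,\xi_q]\}$. We claim that, for large $q$,
\begin{equation}\label{small}
\mu_{1/2}(S)\leq C(\log q)^{-1/2}.
\end{equation}
Define a convex function $G\in C^2(\R)$, with bounded second derivative, by
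$$G''(\xi)=\frac{\xi_+\wedge1}{d(\xi)^2},\qquad d(\xi)=(1-\xi)_++\frac1q,\qquad G(0)=G'(0)=0.$$
It vanishes on $(-\infty,0]$. On $[0,1]$ we have $1-d\leq\xi$, and integration gives
$$\frac1d-1-\log\frac2d\leq G'\leq\frac\xi d.$$
Consequently $(G')^2\leq G''$ and $|G-\log(1/d)|\leq3$ on $[0,1]$. Writing $\ell=G(1)$, we obtain for large $q$
\begin{equation}\label{Gvalues}
|\ell-\log q|\leq3,\qquad\ell\geq1,\qquad G(\xi_q)\geq\tfrac7{10}\ell.
\end{equation}
For $\xi\geq1$ put $y=q(\xi-1)$. Then $G''=q^2$, $G'\leq q(1+y)$ and $G\leq\ell+(1+y)^2$. By Bernoulli's inequality, $(1+y)^2\leq4(1+y/2)^2\leq4\xi^q$. Thus, on all of $\R$,
$$(G')^2\leq4(1+|\xi|^q)\,G'',\qquad0\leq G\leq\ell\,\one_{\{\xi>0\}}+4|\xi|^q.$$
Now \eqref{weighted} and \eqref{normal} yield
\begin{equation}\label{logineq}
\av{G(u(t))}_1+\frac\nu2\int_0^tX_G\,\dif t'\leq\frac\ell2+C\sup_{t'\leq\tau}Y(t')+M(t),\qquad\dif[M]\leq CYX_G\,\dif t.
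\end{equation}
Localizing, taking expectations and using \eqref{supY}, we find $\E\int_0^\tau X_G\dif t\leq C\ell$. It follows that
$$\E\sup_{t\leq\tau}|M(t)|\leq C\Big(\E\sup_{t\leq\tau}Y\Big)^{1/2}\Big(\E\int_0^\tau X_G\,\dif t\Big)^{1/2}\leq C\ell^{1/2}.$$
Let $U=G(u\wedge1)/\ell$. By \eqref{logineq} and Markov's inequality,
$$\PP\big(\av{U(t)}_1>\tfrac6{10}\big)\leq C\ell^{-1/2},\qquad t\leq\tau.$$
Moreover $|\nabla U|^2\leq\ell^{-2}G''(u)|\nabla u|^2$, so \eqref{poincare} gives $\int|U-\av U_1|^2\dif\mu_1\leq C/\ell$. Where $u>\xi_q$ we have $U\geq\frac7{10}$ by \eqref{Gvalues}. At such points either $\av U_1>\frac6{10}$ or $|U-\av U_1|\geq\frac1{10}$. Therefore $\mu_1(u>\xi_q)\leq C\ell^{-1/2}$. Also $\mu_1(u<-2)\leq C2^{-q}$ by \eqref{supY}. Since $\mu_{1/2}\leq2^N\mu_1$, this proves \eqref{small}.

\emph{Step 3: shifting by $L/q$.} Let $q\geq\max\{L,3\}$, so that $\xi_q\geq\frac12$. From $1+y\leq e^y$ we get
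$$\Big|\xi+\frac Lq\Big|^q\leq\begin{cases}
e^{-L/2}|\xi|^q,&-2\leq\xi\leq-L/q,\\
e^{L-q^{1/4}},&-L/q\leq\xi\leq\xi_q,\\
e^{2L}|\xi|^q,&\xi\notin[-2,\xi_q].
\end{cases}$$
We integrate this with $\xi=u$. On $S$ we use H\"older's inequality, \eqref{ui} and \eqref{small}. The result is
\begin{equation}\label{final}
\int\Big|u+\frac Lq\Big|^q\dif\mu_{1/2}\leq Ce^{-L/2}+e^{L-q^{1/4}}+Ce^{2L}(\log q)^{-\frac{\kappa-1}{2\kappa}}.
\end{equation}
Finally, apply \eqref{weighted} with $r=\frac12$ and $F=|\cdot|^q$ to the solution $u+L/q$. It gives
$$\E\av{|u(\tau)+L/q|^q}_{1/2}\leq C\,\E\av{|u(t)+L/q|^q}_{1/2},\qquad t\leq\tau.$$
Averaging over $t$, we see that the left side is at most a constant times the right side of \eqref{final}. None of the constants depends on $L$ or $q$. We choose first $L$ and then $q_1$ large, and the bound is at most $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{holder}]
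Put $K'=2(K+N+2)$, $\theta=K'/q$ and $\delta=2^{-K'-1}$, so that $2^\theta\delta^{1/q}<1$. Choose $q_0\geq q_1(N,\nu,\Lambda,\delta)$ so that $\theta\leq\min\{\beta,1-(N+2)/q\}$ for all $q\geq q_0$. Constants may now depend on $q$. Let
$$\mathcal K^q=\E\|u_0\|_{C^\beta}^q+\E\|H\|^q_{L^q(\OT)}<\infty.$$
Fix $(t,x_0)\in\OT$. For $r\in\{1,\frac12,\frac14,\dots\}$ put $t_r=(t-r^2)_+$ and
$$e(r)=\inf\big\{\|u(t_r)-c\|_{q,r}:\ c\in L^q(\Omega,\F_{t_r})\big\}.$$
We claim that
\begin{equation}\label{rec}
e(r/2)\leq\delta^{1/q}e(r)+Cr^\theta\mathcal K.
\end{equation}
If $t\geq r^2$, then $t_{r/2}=t_r+\frac34r^2$. Given $c$, split $u-c=u'+u''$ from time $t_r$ on. Here $u'$ solves the equation with $H=0$ and starts from $u(t_r)-c$, while $u''$ solves the full equation and starts from zero. Proposition \ref{decay} for $u'$ and \eqref{short} for $u''$ give \eqref{rec}. If $t<r^2$, we use \eqref{short} with $s=0$ and $c=u_0(x_0)$. Since $\|u_0-u_0(x_0)\|_{q,r}\leq Cr^\beta\mathcal K$, we get \eqref{rec} again.

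Repeated use of \eqref{short} with $c=0$ shows that $e(1)\leq C\mathcal K$. Iterating \eqref{rec}, we obtain $e(r)\leq Cr^\theta\mathcal K$. By \eqref{short} once more, for each dyadic $r$ there is a random number $c$ such that
\begin{equation}\label{camp}
\sup_{t_r\leq s\leq t}\|u(s)-c\|_{q,r}\leq Cr^\theta\mathcal K.
\end{equation}

Let $u_r(t,\cdot)=\varphi_r*u(t)$. For $|y-x_0|\leq r$ we have $\varphi_r(\cdot-y)\leq C\varphi_r(\cdot-x_0)$. So \eqref{camp} gives, for such $y$ and $s\in[t_r,t]$,
$$\|u_{r/2}(t,x_0)-u_r(t,x_0)\|_{L^q(\Omega)}+\|u_r(s,y)-u_r(t,x_0)\|_{L^q(\Omega)}\leq Cr^\theta\mathcal K.$$
The constants are uniform in $(t,x_0)$. Hence $u_r(t,x)$ converges in $L^q(\Omega)$ to some $\tilde u(t,x)$, with error at most $Cr^\theta\mathcal K$, and $\|\tilde u(t,x)\|_{L^q(\Omega)}\leq C\mathcal K$. For nearby points we choose $r$ comparable to $|t-s|^{1/2}+|x-y|$, and conclude that
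$$\E|\tilde u(t,x)-\tilde u(s,y)|^q\leq C\mathcal K^q\big(|t-s|+|x-y|\big)^{K+N+2}\qquad\text{on }\OT.$$
By Kolmogorov's criterion in $N+1$ variables \cite[Theorem I.2.1]{RY}, a modification of $\tilde u$ satisfies \eqref{hol1}. Since $u_r(t)\to u(t)$ in $L^2$, and both processes are continuous in $L^2$, this modification is indistinguishable from $u$.

For \eqref{hol2}, replace $C^\beta$ by $L^q$ in $\mathcal K$ and consider only $t\geq t_0$. The case $t<r^2$ then occurs only for $r>\sqrt{t_0}$, where we can take $c=0$. The rest of the proof is unchanged. For the last assertion, set the initial value to zero on the event where its norm exceeds $j$. Set the free terms to zero once $\int_0^t\|H\|^q_{L^q}\dif s$ reaches $j$. Then use local uniqueness and let $j\to\infty$.
\end{proof}

We turn to \eqref{eq} and assume $(\mathrm H_m)$. Let $A^n,B^n,f^n,f_0^n,\sigma^n$ be the mollifications of the coefficients in $(x,\xi)$ at scale $1/n$, with a nonnegative kernel. They satisfy $(\mathrm H_m)$ uniformly in $n$; parabolicity is preserved by Jensen's inequality. Let $J_n$ be mollification in $x$ at scale $1/n$, and put
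$$\Pi_nz=\min\{1,n/\|z\|_{L^2}\}\,J_nz.$$
This map is bounded and Lipschitz from $L^2$ to every $C^j$. It does not increase Lebesgue, Sobolev or H\"older norms and seminorms. A related nonlocal regularization was used in \cite{HZ}.

\begin{prop}[Approximate solutions]\label{approx}
For each $n$ there are predictable processes $u^n$ and $v^n$, smooth in $x$, with the following properties. The process $u^n$ is continuous in every $C^j$ and solves \eqref{lin} with initial value $\Pi_nu_0$ and
\begin{equation}\label{frozen}
(a,b,h,h_0,g)=(A^n,B^n,f^n,f_0^n,\sigma^n)(x,v^n).
\end{equation}
Moreover,
\begin{equation}\label{close}
\sup_{t\leq T}\|v^n(t)-\Pi_nu^n(t)\|_{C^m}\leq1/n.
\end{equation}
For every $K>0$ and $Q=q_0(N,\nu,\Lambda,K,\beta)$ we have, uniformly in $n$,
\begin{equation}\label{unifhol}
\E\|u^n\|^Q_{C^{K/Q}(\OT)}\leq C\big(1+\E\|u_0\|_{C^\beta}^Q\big).
\end{equation}
\end{prop}

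\begin{proof}
Choose $\eta>0$ so that $\|z-z'\|_{L^2}\leq\eta$ implies $\|\Pi_nz-\Pi_nz'\|_{C^m}\leq1/n$. Put $\tau_0=0$, $u^n(0)=\Pi_nu_0$ and $v^n(0)=\Pi_nu^n(0)$. Suppose that both processes are defined up to a stopping time $\tau_j$. Continue $v^n$ by the constant value $\Pi_nu^n(\tau_j)$ and solve the linear equation with data \eqref{frozen}. Keep both processes up to
$$\tau_{j+1}=T\wedge\inf\{t\geq\tau_j:\ \|u^n(t)-u^n(\tau_j)\|_{L^2}\geq\eta\}.$$
Set $v^n=0$ outside $\bigcup_j[0,\tau_j]$. The linear equation with this predictable $v^n$ has a solution that is continuous in $L^2$ on all of $[0,T]$, and it extends the pieces already constructed. By uniform continuity, almost surely $\tau_j=T$ for some $j$. This gives \eqref{close}. Smoothness follows from the second fact in Section 3, because the range of $\Pi_n$ is bounded in every $C^j$.

By \eqref{close}, $\|H\|_{L^Q}\leq C(1+\|v^n\|_{L^Q})\leq C(1+\|u^n\|_{L^Q})$. Also, $H$ is bounded for fixed $n$. So \eqref{Lqest} and Gronwall's lemma give $\E\|H\|^Q_{L^Q(\OT)}\leq C(1+\E\|u_0\|_{L^Q}^Q)$. Now \eqref{unifhol} follows from \eqref{hol1}.
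\end{proof}

\begin{prop}[Estimate in $W^{m,p}$]\label{sobolev}
Let $p\geq2$ and $q>0$. Put $P=mp+2$, $K=P\max\{1,q/p\}$, $Q=q_0(N,\nu,\Lambda,K,\beta)$, and take $\alpha=K/Q$ in \eqref{IDR}. Then $u^n$ satisfies \eqref{mainest} uniformly in $n$. If $q=p$, the right side of \eqref{mainest} also bounds
$$\E\int_0^T\big(\mathcal D(u^n)+\mathcal I(u^n)+\mathcal R(u^n)^P\big)\dif t.$$
\end{prop}

\begin{proof}
We omit the index $n$ and write $\mathcal I,\mathcal D,\mathcal R$ for the values of \eqref{IDR} at $u(t)$. Since $K/\alpha=Q$, estimate \eqref{unifhol} gives
\begin{equation}\label{Rmoment}
\E\sup_{t\leq T}\mathcal R^K\leq C\big(1+\E\|u_0\|_{C^\beta}^Q\big).
\end{equation}
Put $\mathcal V=1+|v|+\sum_{j=1}^m(|\D^ju|+|\D^jv|)^{1/j}$. By \eqref{close},
\begin{equation}\label{V}
\int\mathcal V^P\leq C(\mathcal I+\mathcal R^P),\qquad\|b\|_{C^\alpha}\leq C(1+\|v\|_{C^\alpha})\leq C\mathcal R^\alpha.
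\end{equation}
For $|\gamma|=m$, the process $w=\D^\gamma u$ solves \eqref{lin} with the same $(a,b)$ and with the free terms
$$h^\gamma=\D^\gamma(a\nabla u+h)-a\nabla w,\qquad h_0^\gamma=\D^\gamma h_0,\qquad g^\gamma=\D^\gamma(b\cdot\nabla u+g)-b\cdot\nabla w.$$
By the chain rule, $|\D^ja|+|\D^jb|\leq C\mathcal V^j$ for $j\leq m$, and $|\D^m(h,h_0,g)|\leq C\mathcal V^{m+1}$. The free terms contain no derivative of $u$ of order $m+1$, so
\begin{equation}\label{free}
|h^\gamma|+|h_0^\gamma|+|g^\gamma|\leq C\mathcal V^{m+1},\qquad|w|\leq\mathcal V^m.
\end{equation}
Let $Y=1+\sum_{|\gamma|=m}\|\D^\gamma u\|_{L^p}^p$. Note that $m(p-2)+2(m+1)=P$. Thus \eqref{energy} with $F=|\cdot|^p$ and $\psi=1$ gives
\begin{equation}\label{dY}
\dif Y+\nu\mathcal D\,\dif t\leq C(\mathcal I+\mathcal R^P)\dif t+\dif M.
\end{equation}

For high moments we need $\mathcal D$ to enter $[M]$ with a small constant. Let $\eta\in(0,1)$, and let $\bar b$ be the mollification of $b$ at scale $\eta^{1/\alpha}/\mathcal R$. By \eqref{V}, $|b-\bar b|\leq C\eta$ and $|\diver\bar b|\leq C_\eta\mathcal R$. Integration by parts gives
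$$p\int|w|^{p-2}w\,b\cdot\nabla w=p\int|w|^{p-2}w\,(b-\bar b)\cdot\nabla w-\int|w|^p\diver\bar b.$$
The $\ell^2$ norm of this expression is at most $C\eta(Y\mathcal D)^{1/2}+C_\eta\mathcal RY$. Young's inequality with exponents $P/2$ and $P/(mp)$ gives $\mathcal R^2Y\leq C(\mathcal I+\mathcal R^P)$. Finally, $(\int|w|^{p-1}|g^\gamma|)^2\leq CY\int\mathcal V^P$ by \eqref{free}. Altogether,
\begin{equation}\label{dM}
\dif[M]\leq Y\big(C\eta^2\mathcal D+C_\eta(\mathcal I+\mathcal R^P)\big)\dif t.
\end{equation}

Let $\kappa=q/p$. We choose $\eta$ small and then apply Proposition \ref{interp} with $\varepsilon$ small. With $X=\frac\nu2\mathcal D$ and $Z=C\mathcal R^P$, the inequalities \eqref{dY} and \eqref{dM} become
$$\dif Y+X\dif t\leq Z\dif t+\dif M,\qquad\dif[M]\leq Y(\kappa^{-1}X+Z)\dif t.$$
By Proposition \ref{moment} and \eqref{Rmoment}, the right side of \eqref{mainest} bounds $\E\sup_tY^\kappa+\E\int_0^TY^{\kappa-1}\mathcal D\,\dif t$. Since $\|u\|_{W^{m,p}}\leq C(Y^{1/p}+\mathcal R)$ and $q\leq K$, the first assertion follows. For the second, we have $\kappa=1$ and use Proposition \ref{interp} again.
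\end{proof}

The last step uses the familiar $L^1$ method (cf.\ \cite{HZ}).

\begin{prop}[Stability in $L^1$]\label{stab}
For $i=1,2$, let $u_i$ be a weak solution of \eqref{eq} with the additional term $(\diver e^i+e_0^i)\dif t+\sum_k\tilde e^i_k\dif W_k$ on the right. Let $\mathcal E=\sum_i(|e^i|+|e^i_0|+|\tilde e^i|)$ and $z=u_1-u_2$. Then, for all $\delta\in(0,1)$,
$$\sup_{t\leq T}\E\|z(t)\|_{L^1}\leq C\,\E\Big(\|z(0)\|_{L^1}+\delta+\delta\|\nabla u_2\|_{L^2(\OT)}^2+\delta^{-1}\|\mathcal E\|^2_{L^2(\OT)}\Big).$$
Moreover, two weak solutions of \eqref{eq} defined up to a stopping time coincide up to that time on the event where their initial values agree.
\end{prop}

\begin{proof}
The process $z$ solves \eqref{lin} with $(a,b)=(A,B)(x,u_1)$ and with free terms in $L^2(\OT)$ that satisfy
$$|h|+|g|\leq C|z|(1+|\nabla u_2|)+\mathcal E,\qquad|h_0|\leq C|z|+\mathcal E.$$
For $F(\xi)=(\delta^2+\xi^2)^{1/2}$ we have $|F'|\leq1$, $F''\leq1/\delta$ and $\xi^2F''\leq\delta$. Thus \eqref{energy} with $\psi=1$ gives
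$$\dif\int F(z)\leq C\int\big[F(z)+\delta(1+|\nabla u_2|^2)+\delta^{-1}\mathcal E^2\big]\dif t+\dif M.$$
Localization and Gronwall's lemma prove the estimate. If $\mathcal E=0$, we run the same argument on the event $\{z(0)=0\}$, stopping also when $\int_0^t\|\nabla u_2\|_{L^2}^2\dif s$ reaches $j$. Letting $\delta\to0$ and then $j\to\infty$ gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Uniqueness is part of Proposition \ref{stab}. For existence we may assume that $\|u_0\|_{W^{m,p}}+\|u_0\|_{C^\beta}$ is bounded. Indeed, let $\Omega_j$ be the event on which this sum is at most $j$. By Proposition \ref{stab}, the solutions starting from $\one_{\Omega_j}u_0$ can be patched together, and \eqref{mainest} follows by monotone convergence.

Apply Proposition \ref{sobolev} with the pairs $(p,q)$, $(p,p)$ and $(2,2)$. Together with \eqref{unifhol}, this shows that $(u^n)$ is bounded in
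\begin{equation}\label{bounds}
L^4(\Omega;C^\alpha(\OT))\cap L^2(\Omega\times(0,T);W^{m+1,2})
\end{equation}
for some $\alpha>0$. It also shows that the functions $\mathcal V=\mathcal V^n$ are bounded in $L^P(\Omega\times\OT)$, where $P\geq4$.

Each $u^n$ solves \eqref{eq} with additional terms as in Proposition \ref{stab}, of size at most
$$C\min\{1,|v^n-u^n|+1/n\}\,\big(1+|u^n|+|v^n|+|\nabla u^n|\big).$$
The minimum tends to zero in measure by \eqref{close} and \eqref{bounds}, and the last factor is bounded in $L^4(\Omega\times\OT)$. So these terms tend to zero in $L^2(\Omega\times\OT)$. Since $\Pi_nu_0\to u_0$ in $L^1(\Omega\times\T^N)$, Proposition \ref{stab} shows that $(u^n)$ is Cauchy in $L^1(\Omega\times\OT)$. By interpolation with \eqref{bounds}, it converges in $L^2(\Omega;C(\OT))$ and in $L^2(\Omega\times(0,T);W^{1,2})$. The limit $u$ is therefore a weak solution of \eqref{eq}. Lower semicontinuity and Fatou's lemma give \eqref{mainest} and
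\begin{equation}\label{gain}
u\in L^2(0,T;W^{m+1,2})\cap L^{p+2/m}(0,T;W^{m,p+2/m})\qquad\text{almost surely},
\end{equation}
because $P/m=p+2/m$.

It remains to prove continuity in $W^{m,p}$. Let $|\gamma|=m$ and $w=\D^\gamma u$. By \eqref{free}, the free terms in the equation for $\D^\gamma u^n$ are bounded in $L^{P/(m+1)}(\Omega\times\OT)$, and $P/(m+1)\geq2$. Along a subsequence they converge weakly to predictable limits. The leading coefficients converge boundedly in measure, and $\nabla\D^\gamma u^n$ converges weakly in $L^2(\Omega\times\OT)$. Lebesgue and It\^o integration are bounded linear maps, hence weakly continuous. So $w$ solves \eqref{lin} with $(a,b)=(A,B)(x,u)$ and $H\in L^{P/(m+1)}(\OT)$. Since $w\in L^{P/m}(\OT)$, H\"older's inequality gives $|w|^{p-2}H^2\in L^1(\OT)$. Proposition \ref{Lq} now shows that $w\in C([0,T];L^p)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{smoothing}]
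Say that $u$ \emph{enters} a space $\mathcal X$ if there are arbitrarily small deterministic times $s>0$ such that $u(s)\in\mathcal X$ almost surely. We regard $u$ as a solution of \eqref{lin} with $H\leq C(1+|u|)$.

Suppose that $u(s)\in L^q$ almost surely, with $q\geq2$. By Proposition \ref{Lq} and the periodic version of \eqref{sob}, $u\in L^{q(1+1/N)}((s,T)\times\T^N)$ almost surely. Starting from $q=2$ and using Fubini's theorem, we see that $u$ enters every $L^q$ with $q<\infty$. By Proposition \ref{Lq} it then stays continuous in that space. Theorem \ref{holder} now provides a deterministic $\beta>0$ such that $u(s)\in C^\beta$ almost surely for every $s>0$.

By definition $u$ enters $W^{1,2}$. By uniqueness, Theorem \ref{main} and \eqref{gain} can be applied from any positive time at which their hypotheses hold. If $u$ enters $W^{j,2}$ with $j<m$, it therefore enters $W^{j+1,2}$. If it enters $W^{m,p}$, it enters $W^{m,p+2/m}$. Hence $u$ enters $W^{m,p}$ for every $p<\infty$. Theorem \ref{main} and the Sobolev embedding complete the proof.
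\end{proof}

\begin{proof}[Proof of Corollary \ref{noshock}]
Multiply $B=\partial_\xi\Phi$ by a smooth compactly supported function of $\xi$ that equals $1$ on $[-j,j]$, and define $A$ from the truncated $B$. Then $(\mathrm H_m)$ holds with $\Lambda$ depending on $j$. Theorem \ref{main} gives a solution $u$ with initial value $u_0\one_{\{\|u_0\|_{L^\infty}\leq j\}}$.

Let $F\geq0$ be a convex $C^2$ function with bounded second derivative that vanishes exactly on $[-j,j]$. By \eqref{energy}, $\int F(u)$ is a nonnegative local supermartingale starting from zero. Hence $|u|\leq j$, and $u$ solves the equation without truncation. By Proposition \ref{stab} these solutions can be patched together as $j\to\infty$. Any two continuous solutions solve the same truncated equation until one of them leaves $[-j,j]$, so the same proposition gives uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
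Let $u^n$ now denote the Picard iterates for the mild form of \eqref{high}, with $u^0=u_0$. We use \cite[Propositions 4.1 and 4.2]{H} and the proof of the latter, with the exponents $sp$ and $sq$. They show that $u^n$ converges to the mild solution $u$ in $L^q(\Omega\times(0,T);L^p)$, that $u$ is continuous in $W^{1,sp}$, and that
\begin{equation}\label{picard}
\E\sup_{t\leq T}\|u^n(t)\|_{W^{1,sp}}^{sq}\leq C\big(1+\E\|u_0\|_{W^{1,sp}}^{sq}\big)
\end{equation}
uniformly in $n$.

The semigroup $\mathcal S$ generated by $\mathcal A$ is analytic on each $H^{\theta,p}$. For $\theta\leq m$ and $t\leq T$, it maps $H^{\theta,p}$ to $W^{m,p}$ with norm at most $Ct^{-(m-\theta)/2l}$ (see \cite[Chapter V]{Am}). Fix $s'\in(m-1,s)$. For $|\gamma|\leq2l-1$, the norm of $\mathcal S(t)\D^\gamma:H^{s',p}\to W^{m,p}$ is then at most $Ct^{-(m-s'+2l-1)/2l}$, which is integrable.

Choose $r>q$ with $\frac{m-s'}{2l}<\frac12-\frac1r$. By the factorization estimate \cite[Corollary 3.5]{Br}, the stochastic convolution of a predictable $\Psi\in L^r(0,T;H^{s',p})$ is continuous in $W^{m,p}$. The $r$-th moment of its supremum is at most $C\E\int_0^T\|\Psi\|^r_{H^{s',p}}\dif t$. We apply this to $\Psi$ cut off at stopping times and use Lenglart's inequality \cite[Proposition IV.4.7]{RY} to get
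$$\E\sup_{t\leq T}\Big\|\int_0^t\mathcal S(t-t')\Psi(t')\,\dif W_k(t')\Big\|_{W^{m,p}}^q\leq C\,\E\sup_{t\leq T}\|\Psi(t)\|^q_{H^{s',p}}.$$

Let $K_n=\E\sup_t\|u^n(t)\|_{W^{m,p}}^q$, and let $L$ be the expression in parentheses in \eqref{sharpest}. The two convolution estimates, Proposition \ref{comp} and \eqref{picard} give
$$K_n\leq C\big(L+K_{n-1}^{s/m}\big)\leq C'L+\tfrac12K_{n-1},\qquad K_0\leq L.$$
Thus $\sup_nK_n\leq CL$, and \eqref{sharpest} follows by lower semicontinuity. By Proposition \ref{comp}, $f_\gamma(u)$ and $\sigma_k(\cdot,u)$ have bounded paths in $H^{s',p}$. Each term in the mild formula for $u$ is therefore continuous in $W^{m,p}$.

For the last assertion, let $1\leq s<m-1$. Consider $\partial_tu=\partial_x^2u+\partial_x\sin u$ on $\T^1$, which has the form \eqref{high} with $\mathcal A=\partial_x^2-1$. Let $u_0=\lambda\phi$, where $\lambda$ is large and $\phi$ is smooth and periodic with $\phi(x)=x$ for $|x|\leq\frac14$. Then
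$$u(t)=\lambda e^{t\partial_x^2}\phi+z(t),\qquad z(t)=\int_0^t\partial_xe^{(t-t')\partial_x^2}\sin u(t')\,\dif t'.$$
The norm of $\partial_xe^{t\partial_x^2}$ on $L^\infty(\R)$ is at most $Ct^{-1/2}$. Hence $\|u(t)-\lambda\phi\|_{L^\infty}\leq C/\lambda$ for $t\leq\lambda^{-2}$. In the formula for $z(\lambda^{-2})$, we replace $\sin u$ first by $\sin\lambda\phi$ and then by $\sin\lambda x$. On $\{|x|\leq\frac18\}$ each replacement costs $O(\lambda^{-2})$, the second by the Gaussian decay of the heat kernel. Therefore
$$z(\lambda^{-2},x)=(1-e^{-1})\lambda^{-1}\cos\lambda x+O(\lambda^{-2}),\qquad|x|\leq\tfrac18.$$
It follows that
$$c\lambda^{-1}\leq\|\Delta^m_{\pi/\lambda}z(\lambda^{-2})\|_{L^p}\leq(\pi/\lambda)^m\|\partial_x^mz(\lambda^{-2})\|_{L^p},$$
so $\|u(\lambda^{-2})\|_{W^{m,p}}\geq c\lambda^{m-1}-C\lambda$. The right side of \eqref{sharpest} is $O(\lambda^{sq})$, so the estimate fails as $\lambda\to\infty$.
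\end{proof}

\end{document}
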